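# Undecidability of equivalence for erasing pattern languages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Patterns are words made of letters and variables. A pattern generates all the words obtained by uniformly replacing its variables with possibly empty words. Inclusion of these *erasing pattern languages* was shown undecidable in the 1990s, while their equivalence problem has remained open. Here, we settle this problem. We first show that, although patterns have no union operator, the erasure of variables can express a disjunction of conditions on factors. Then, we prove that equivalence is undecidable over every finite alphabet with at least two letters, even when one pattern is fixed and the other has a bounded number of variables. Finally, we prove that undecidability persists when one letter of the alphabet is barred from the patterns. This is tight, as barring two letters is known to yield decidability. It also follows that patterns cannot be minimised effectively, and that the conjecture of Ohlebusch and Ukkonen fails over every finite alphabet it concerns.

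## 1 Introduction

Patterns are among the simplest ways to describe words with repeated parts. The pattern $x\,a\,y\,x$, for instance, describes the words made of some word, the letter $a$, a second word, and the first word again. Angluin [2] introduced patterns in the context of inductive inference, and Shinohara [16] considered the *erasing* variant, in which a variable may stand for the empty word. Patterns are also the two sides of a word equation, and a basic fragment of regular expressions with backreferences.

A first question about such a formalism is whether one can tell when two descriptions define the same language. For non-erasing patterns this is easy, since equivalent patterns are equal up to renaming [2]. For erasing patterns, the question goes back to Jiang, Kinber, Salomaa, Salomaa and Yu [8], and decidability was conjectured in [9]. It is commonly regarded as the main open decision problem on pattern languages (see [7]). One difficulty is that equivalence depends on the alphabet: $x\,a\,y\,b\,z$ and $x\,ab\,z$ are equivalent over $\{a,b\}$, but the word $acb$ separates them over $\{a,b,c\}$.

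**Contributions.** We prove that equivalence of erasing patterns is undecidable over every fixed finite alphabet with at least two letters. In fact, there is a single pattern $\beta$ for which one cannot decide whether a given pattern is equivalent to $\beta$ (Theorem 9). We then determine exactly how the answer depends on the letters that the patterns may use (Theorem 11).

Our proof shares the idea of padding with the undecidability proof of André, Dépernet and Lefaucheux [1] for opacity control in timed automata. There, an equality between two sets of observations must express one exact comparison, although both sets also contain many defective observations. These are not prevented. Instead, padding branches reproduce every defective observation on the other side, and miss only the complete one. Two preliminary gadgets fix the shape of the object being compared. Our padding plays a similar role, with substitutions in the place of strategies: $\beta$ reproduces every word that a larger pattern $\alpha$ generates by a defective substitution, and misses a word encoding a halting computation.

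In an automaton, padding is just one more branch. A pattern has no branches. Moreover, equivalent patterns have the same shortest word, so letters added to $\beta$ must also be added to $\alpha$, where they create new words to be covered. Our new ingredient is a form of padding that can be placed in both patterns. It uses variables that hold each other in place, arranged so that any single defect releases one of them, and with it a chain leading to the variables that distinguish $\alpha$ from $\beta$.

**Related work.** Earlier results fall into three lines of work.

First, *inclusion* was proved undecidable by Jiang, Salomaa, Salomaa and Yu [9]. Freydenberger and Reidenbach [7] extended this to every fixed finite alphabet with at least two letters. Bremer and Freydenberger [3] bounded the number of variables, and also encoded Collatz iterations into patterns. Kucherov and Rusinowitch [10] proved undecidability of a related problem on factors. We take from these works the classical scheme of describing invalid computations by a finite list of error patterns. Their reductions do not provide the converse inclusion needed for equivalence.

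Second, equivalence is decidable for terminal-free patterns [5, 9], and when two letters of the alphabet occur in neither pattern [14]. In these cases, two patterns are equivalent exactly when each is a morphic image of the other. Ohlebusch and Ukkonen [14] conjectured this criterion for all patterns over alphabets with at least three letters. Reidenbach [15] refuted it for three and four letters. Like the example above, his counterexamples match letters of one pattern inside the values of variables of the other, and we use this phenomenon too.

Third, equivalence is undecidable for *extensions* of patterns, such as regular expressions with backreferences [6]. Closest to our result, Nowotka and Wiedenhöft proved undecidability for erasing patterns whose variables carry regular constraints [12] or length constraints [13]. To the best of our knowledge, the problem without constraints has remained open for every finite alphabet with at least two letters.

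**Outline.** Section 2 recalls the definitions. Section 3 shows how erasure expresses a disjunction. We prove undecidability in Section 4, and extend it to patterns that omit one letter in Section 5.

## 2 Preliminaries

We fix a finite non-empty alphabet $\Sigma$ of *letters* (or *terminals*) and a disjoint infinite set $X$ of *variables*. The empty word is $\varepsilon$. We write $U\sqsubseteq W$ when $U$ is a factor of $W$, that is, when $W=PUQ$ for some words $P,Q$. A *run* of a letter is a maximal block of consecutive occurrences of this letter.

### 2.1 Patterns

**Definition 1 (Pattern language).** A *pattern* is a word over $\Sigma\cup X$. It is *terminal-free* if it contains no letter. A *substitution* is a morphism $\sigma:(\Sigma\cup X)^*\to\Sigma^*$ fixing every letter. The *language* of a pattern $\alpha$ is
$$L(\alpha)=\{\sigma(\alpha)\mid \sigma\text{ is a substitution}\}.$$

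**Example 2.** The language of $u^2v^3$ contains $b^k$ for every $k\neq1$, since every such $k$ is a sum of twos and threes. It does not contain $b$.

A substitution *erases* a set $V$ of variables if it maps all of them to $\varepsilon$. We denote by $\alpha\setminus V$ the pattern obtained by deleting from $\alpha$ all occurrences of these variables. Thus
$$L(\alpha\setminus V)=\{\tau(\alpha)\mid\tau\text{ erases }V\}\subseteq L(\alpha).\tag{1}$$
A word *contains* a pattern $\pi$ if it has a factor in $L(\pi)$. Otherwise it *avoids* $\pi$.

### 2.2 The equivalence problem

Let $T\subseteq\Sigma$. The letters of $\Sigma\setminus T$ are called *spare*.

> **$\mathrm{EQ}(\Sigma,T)$ problem:**
>
> INPUT: Two patterns $\alpha$ and $\beta$ whose letters all belong to $T$.
>
> PROBLEM: Does $L(\alpha)=L(\beta)$ hold, with variables ranging over $\Sigma^*$?

The usual equivalence problem is $\mathrm{EQ}(\Sigma,\Sigma)$. Membership of a word in $L(\alpha)$ is decidable, as only its factors need to be tried as values of the variables. Hence inequivalence is recursively enumerable, and all these problems belong to $\Pi^0_1$.

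### 2.3 Conway functions

A *Conway function* is a map $g$ from positive integers to positive integers, given by a modulus $p\ge3$ and by integers $\lambda_i\ge1$ and $\mu_i\ge0$ for $0\le i<p$, such that
$$g(pq+i)=\lambda_iq+\mu_i .$$

**Lemma 3 (Conway [4]).** There is a Conway function $g$ such that the set $H=\{n\ge2\mid g^k(n)=1\text{ for some }k\}$ is $\Sigma^0_1$-complete.

Appendix A recalls how this form of the result follows from counter machines.

## 3 Expressing disjunction by erasure

In Sections 3 and 4, $a$ and $b$ are two distinct letters of $\Sigma$. We first replace single patterns by lists of patterns compared factor-wise. We then build a list in which some variables can be erased as soon as one test, among many, fails.

### 3.1 Systems

**Definition 4 (System).** A *system* is a finite list $\mathcal S=(C_1,\dots,C_m)$ of patterns, called *rows*, which may share variables. Given two substitutions $\tau$ and $\sigma$, we write $\tau\sqsubseteq_{\mathcal S}\sigma$ if $\tau(C_j)\sqsubseteq\sigma(C_j)$ for all $j$.

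For $M\ge1$, we turn $\mathcal S$ into the pattern
$$\langle\mathcal S\rangle_M=\prod_{j=1}^m z_j\;a^M\,z'_j\,C_j\,z''_j\;a^M ,$$
where the $z_j,z'_j,z''_j$ are $3m$ new variables.

**Lemma 5.** Let $V$ be a set of variables of $\mathcal S$, let $\alpha=\langle\mathcal S\rangle_M$, and let $\beta=\alpha\setminus V$.

1. If for every $\sigma$ some $\tau\sqsubseteq_{\mathcal S}\sigma$ erases $V$, then $L(\alpha)=L(\beta)$.
2. If there is a $\sigma$ such that no $\sigma(C_j)$ has the factor $a^M$, and no $\tau\sqsubseteq_{\mathcal S}\sigma$ erases $V$, then $L(\alpha)\ne L(\beta)$.

*Proof.* For the first item, fix $\sigma$ and take $\tau$ as in the assumption. Write $\sigma(C_j)=P_j\,\tau(C_j)\,Q_j$. Redefine $\tau$ on the new variables by $\tau(z_j)=\sigma(z_j)$, $\tau(z'_j)=\sigma(z'_j)P_j$ and $\tau(z''_j)=Q_j\sigma(z''_j)$. Then $\tau(\alpha)=\sigma(\alpha)$, and we conclude by (1).

For the second item, redefine $\sigma$ on the new variables by $\sigma(z_j)=b$ and $\sigma(z'_j)=\sigma(z''_j)=\varepsilon$. Then
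$$\sigma(\alpha)=bW_1\,bW_2\cdots bW_m\qquad\text{with } W_j=a^M\sigma(C_j)\,a^M .$$
Each $W_j$ has at most two disjoint occurrences of $a^M$. Indeed, if $\sigma(C_j)\in a^*$ then $|W_j|<3M$. Otherwise, only the first and last runs of $a$ in $W_j$ have length at least $M$, and both are shorter than $2M$.

Now let $\tau(\alpha)=\sigma(\alpha)$. The $2m$ displayed copies of $a^M$ in $\alpha$ give $2m$ disjoint occurrences of $a^M$ in this word, each lying within some $W_j$. So each $W_j$ receives exactly two of them. As their order is preserved, these are the two copies surrounding $C_j$. What lies between them includes none of the first $M$ or last $M$ letters of $W_j$, hence $\tau(C_j)\sqsubseteq\sigma(C_j)$. Thus $\tau\sqsubseteq_{\mathcal S}\sigma$, and $\tau$ does not erase $V$. By (1), $\sigma(\alpha)\notin L(\beta)$. ∎

### 3.2 Latches and gates

A *latch* is a variable to which we attach a *colour* in $\{a,b\}$. A *gate* is a row $s\,o\,s'$, where $s$ and $s'$ are latches of the same colour (possibly $s=s'$) and $o$ is a new latch of the other colour. We say that $s$ and $s'$ *feed* $o$.

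The intuition is as follows. Suppose that the gate has the value $bab$, each latch being equal to its colour. While $s$ and $s'$ keep their values, $o$ cannot be erased, as $bb$ is not a factor of $bab$. On the other hand, whatever the three values are, $o$ can be erased together with either of its neighbours.

**Lemma 6.** Let $t_1,\dots,t_N$ be latches, with $N\ge1$. Let $R$ be a terminal-free pattern in which they do not occur, and let $e\in\{a,b\}$. There is a terminal-free system $\mathcal G$, whose rows are built from $R$, the $t_i$ and new *inner* latches, with the following properties.

1. Let $\sigma$ be any substitution and let $I\subseteq\{1,\dots,N\}$ be non-empty. Suppose that $\tau$ erases the variables of $R$ and the $t_i$ with $i\in I$, and agrees with $\sigma$ on the other $t_i$. Then $\tau$ can be redefined on the inner latches so that $\tau\sqsubseteq_{\mathcal G}\sigma$.
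2. Suppose that $\sigma(R)=e$ and that $\sigma$ maps every latch to its colour. Then $\sigma$ maps every row to a word of length at most 3. Moreover, every $\tau\sqsubseteq_{\mathcal G}\sigma$ that erases none of the $t_i$ satisfies $\tau(R)=e$.

*Proof.* A gate $s\,o\,s$ changes the colour, so at most two gates make any two latches feed a common latch, directly or indirectly. Repeating this, we obtain a latch $o^*$ that is fed, directly or indirectly, by every $t_i$. With one more gate if needed, its colour is not $e$. The rows of $\mathcal G$ are these gates, the $N$ one-variable rows $t_i$, and the row $o^*R\,o^*$.

For the first item, let $E$ consist of the $t_i$ with $i\in I$ and of all the latches that they feed, directly or indirectly. Let $\tau$ erase $E$ and agree with $\sigma$ on the other latches. Consider a gate $s\,o\,s'$. If $o\notin E$, then $s,s'\notin E$ and the value of the gate is unchanged. If $o\in E$, then $s\in E$ or $s'\in E$, so the new value is $\sigma(s)$, $\sigma(s')$ or $\varepsilon$. Each row $t_i$ is unchanged or becomes empty. The last row becomes empty since $o^*\in E$. Hence $\tau\sqsubseteq_{\mathcal G}\sigma$.

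For the second item, the bound on lengths is clear. The row $t_i$ forces $\tau(t_i)$ to be the colour of $t_i$, as it is not empty. Consider the gates in the order of their creation. If $s$ and $s'$ have colour $b$, then by induction $b\,\tau(o)\,b\sqsubseteq bab$, whence $\tau(o)=a$. The other colour is symmetric. So $\tau$ maps every latch to its colour, and the same argument on the last row gives $\tau(R)=e$. ∎

### 3.3 Tests and locks

**Definition 7 (Test, lock).** A *test* over a set $V$ of variables is a pair $(\delta,\pi)$, where $\delta$ is a terminal-free pattern over $V$ and $\pi$ is a pattern with no variable in $V$. A substitution $\sigma$ *passes* the test if $\sigma(\delta)$ avoids $\pi$, and *fails* it otherwise.

A *lock* for the test is a pattern $\hat\pi$ obtained by inserting into $\pi$ some occurrences of one new latch $t$. We denote by $\pi^\circ$ the word obtained from $\hat\pi$ by replacing $t$ with its colour and erasing all other variables.

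When several tests are given, we always rename variables so that their locks have pairwise disjoint sets of variables.

For instance, the test $(x,aa)$ has the lock $a\,t\,a\,t$, with $t$ of colour $b$. If $\sigma(t)=b$, the row $a\,t\,a\,t\,x$ has the value $abab\,\sigma(x)$. Erasing $t$ and $x$ leaves $aa$, which is a factor of this value exactly when $\sigma$ fails the test.

**Proposition 8.** Let $(\delta_i,\pi_i)$, for $1\le i\le N$, be tests over $V$, with locks $\hat\pi_i$ and latches $t_i$. Let $R$ be a terminal-free pattern over $V$, and let $e\in\{a,b\}$. Let $\mathcal S$ consist of the rows $\hat\pi_i\,\delta_i$ and of the rows of the system $\mathcal G$ of Lemma 6.

1. If $\sigma$ fails some test, then some $\tau\sqsubseteq_{\mathcal S}\sigma$ erases $V$.
2. Suppose that $\sigma(R)=e$ and that $\pi_i^\circ\,\sigma(\delta_i)$ avoids $\pi_i$ for every $i$. Then $\sigma$ can be redefined outside $V$ so that every $\tau\sqsubseteq_{\mathcal S}\sigma$ satisfies $\tau(R)=e$. The resulting $\sigma$ maps each row $\hat\pi_i\delta_i$ to $\pi_i^\circ\sigma(\delta_i)$, and every other row to a word of length at most 3.

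*Proof.* For the first item, take $i$ and a substitution $\rho$ with $\rho(\pi_i)\sqsubseteq\sigma(\delta_i)$. Let $\tau$ erase $V$ and $t_i$, agree with $\rho$ on the variables of $\pi_i$, and agree with $\sigma$ on the variables of the other locks. Then $\tau(\hat\pi_i\delta_i)=\rho(\pi_i)$ is a factor of $\sigma(\hat\pi_i\delta_i)$. For $j\ne i$, the word $\tau(\hat\pi_j\delta_j)=\sigma(\hat\pi_j)$ is a prefix of $\sigma(\hat\pi_j\delta_j)$. Lemma 6(1), with $I=\{i\}$, handles the remaining rows.

For the second item, let $\sigma$ map every latch to its colour and erase the variables of every $\pi_i$. The rows then have the stated values. Let $\tau\sqsubseteq_{\mathcal S}\sigma$. If $\tau$ erased some $t_i$, then $\tau(\pi_i)=\tau(\hat\pi_i)$ would be a factor of $\pi_i^\circ\sigma(\delta_i)$, contrary to the assumption. So Lemma 6(2) applies. ∎

## 4 Undecidability in the general case

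Proposition 8 provides the padding. It remains to find tests that a substitution can pass only by encoding a trajectory of a Conway function. The patterns $\delta$ must be terminal-free, since they have to vanish when $V$ is erased. We therefore let two variables play the part of $a$ and $b$, and test their values too.

**Theorem 9.** Let $|\Sigma|\ge2$. There are a pattern $\beta$ and a computable sequence of patterns $(\alpha_n)_{n\ge2}$, all with the same variables, such that $\{n\mid L(\alpha_n)=L(\beta)\}$ is $\Pi^0_1$-complete. In particular, $\mathrm{EQ}(\Sigma,\Sigma)$ is undecidable.

*Proof.* Take $g$ and $H$ from Lemma 3, with parameters $p,\lambda_i,\mu_i$. We will ensure that $L(\alpha_n)=L(\beta)$ iff $n\notin H$.

We encode a sequence of positive integers by the word
$$[n_0,\dots,n_k]=aa\,b^{n_0}\,aa\,b^{n_1}\cdots aa\,b^{n_k}\,aa .$$
Let $V=\{x_a,x_b,y\}$ and
$$\Omega_n=x_a^2\;x_b^{\,n}\;x_a\,y\,x_a\;x_b\;x_a^2 .$$
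Our tests over $V$ form three components. For a substitution $\sigma$ with $\sigma(x_a)\neq\varepsilon$:

1. the first ensures that $\sigma(x_a)=a$, $\sigma(x_b)=b$ and $\sigma(y)\in\{a,b\}^*$;
2. the second ensures that $\sigma(\Omega_n)$ encodes a sequence leading from $n$ to $1$;
3. the third checks that this sequence follows $g$.

**First component.** It consists of the following tests:

- (A1) $(xx,\ cd)$, for all $x\in V$, $c\in\Sigma\setminus\{a,b\}$ and $d\in\Sigma$;
- (A2) $(x_a,\ aa)$, and $(x_ax_a,\ ba^jb)$ for $j\in\{0,1,2\}$;
- (A3) $(x_ax_bx_a,\ aa)$, $(x_b,\ bab)$ and $(x_b,\ bb)$.

Suppose that $\sigma(x_a)\ne\varepsilon$ and that $\sigma$ passes these tests. By (A1), the three variables have values in $\{a,b\}^*$.

By (A2), $\sigma(x_a)$ has no factor $aa$. If it contained a $b$, then in $\sigma(x_ax_a)$ the last $b$ of the first copy and the first $b$ of the second copy would be separated by at most two letters $a$. This is excluded by (A2), so $\sigma(x_a)=a$.

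By (A3), $a\,\sigma(x_b)\,a$ has no factor $aa$. So $\sigma(x_b)$ is non-empty, and any $a$ in it lies between two letters $b$ of $\sigma(x_b)$. As $bab$ and $bb$ are excluded, $\sigma(x_b)=b$.

Conversely, every $\sigma$ with $\sigma(x_a)=a$, $\sigma(x_b)=b$ and $\sigma(y)\in\{a,b\}^*$ passes these tests. In the next two components we consider only such substitutions.

**Second component.** It consists of the tests $(\Omega_n,\ aaa)$ and $(\Omega_n,\ bab)$.

We have $\sigma(\Omega_n)=aa\,b^n\,a\,\sigma(y)\,a\,b\,aa$. The two tests are passed iff all runs of $a$ in this word have length exactly 2. Equivalently,
$$\sigma(\Omega_n)=[n_0,\dots,n_k]\quad\text{for some sequence with } k\ge1,\ n_0=n,\ n_k=1 .\tag{2}$$
Every such sequence is obtained from a suitable value of $y$.

**Third component.** Let $u,v,w,z$ be variables. The tests are
$$\big(\,x_a^3\,x_b\,x_a^3\,x_b\,\Omega_n\ ,\ \ aaa\,w\,aaa\,z\,\theta\,\big),$$
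where $\theta$ ranges over the following patterns, for all $0\le i<p$:
$$
\begin{array}{lll}
\text{(C1)} & aa\;u^p\,w^i\;aa\;u^{\lambda_i}\,w^{\mu_i+1} & \\[2pt]
\text{(C2)} & aa\;v^p\,w^i\;aa\;w^j\,a & \text{for } 0\le j<\mu_i,\\[2pt]
\text{(C3)} & aa\;u^p\,v^p\,w^{p+i}\;aa\;u^{\lambda_i}\,w^{\mu_i+j}\,a & \text{for } 0\le j<\lambda_i .
\end{array}
$$

Assume (2), and let $W=[n_0,\dots,n_k]$. The tested word is $aaa\,b\,aaa\,b\,W$. It has exactly two occurrences of $aaa$, so any match gives $w$ the value $b$. As $\theta$ begins with $a$, a test fails iff $W$ contains the pattern $\theta$ with $w$ replaced by $b$. (Using $w$ keeps the letter $b$ out of these tests, which will matter in Section 5.)

*Claim A. If $n_{\ell+1}\ne g(n_\ell)$ for some $\ell<k$, then some test of this component fails.*

Write $n_\ell=pq+i$ with $0\le i<p$, so that $g(n_\ell)=\lambda_iq+\mu_i$. We exhibit a match within the factor $aa\,b^{n_\ell}\,aa\,b^{n_{\ell+1}}\,a$ of $W$.

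- If $n_{\ell+1}>g(n_\ell)$, use (C1) with $u=b^q$.
- If $n_{\ell+1}<\mu_i$, use (C2) with $v=b^q$ and $j=n_{\ell+1}$.
- Otherwise $\mu_i\le n_{\ell+1}<\lambda_iq+\mu_i$. Write $n_{\ell+1}=\lambda_im+\mu_i+j$ with $0\le j<\lambda_i$ and $0\le m<q$. Use (C3) with $u=b^m$ and $v=b^{q-m-1}$.

*Claim B. If $n_0,\dots,n_k$ are pairwise distinct and $n_{\ell+1}=g(n_\ell)$ for all $\ell<k$, then all tests of this component are passed.*

We first show that $U^3\sqsubseteq W$ implies $U\in b^*$. We have $U\notin a^+$, as $W$ has no factor $aaa$. Suppose that $U$ contains both letters. Then the infinite word $UUU\cdots$ has a factor $ab^ja$, with $1\le j<|U|$, that starts in the first copy of $U$. This occurrence lies within $U^2$, so $ab^ja$ occurs twice in $U^3$. This is impossible because the $n_\ell$ are distinct.

Suppose now that some $\theta$, with $w=b$, matches a factor of $W$. Since $p\ge3$, those of $u$ and $v$ that occur in $\theta$ take values in $b^*$, say $u=b^m$ and $v=b^{m'}$. As $W$ has no factor $aaa$, the match begins with $aa\,b^{n_\ell}\,aa\,b$ for some $\ell<k$. There are three cases.

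- For (C1), $n_\ell=pm+i$ and $n_{\ell+1}\ge\lambda_im+\mu_i+1>g(n_\ell)$.
- For (C2), $n_\ell=pm'+i$ and $n_{\ell+1}=j<\mu_i\le g(n_\ell)$.
- For (C3), $n_\ell=p(m+m'+1)+i$ and $n_{\ell+1}=\lambda_im+\mu_i+j<\lambda_i(m+1)+\mu_i\le g(n_\ell)$.

Each case contradicts $n_{\ell+1}=g(n_\ell)$, which proves the claim.

**The locks.** In every test $(\delta,\pi)$ above, $\pi$ begins with a word of letters of the form $c\,f^j\,d$, where $f\in\{a,b\}$, $c\ne f$, $d\neq f$ and $0\le j\le2$. We choose $f$ as follows:

- if $\pi$ begins with $aa$, then $f=b$;
- if $\pi=ba^jb$, which includes $bb$ and $bab$, then $f=a$;
- if $\pi=cd$ as in (A1), then $f$ is a letter of $\{a,b\}$ other than $d$.

We obtain $\hat\pi$ by inserting $t^3$ after every occurrence in $\pi$ of a letter other than $f$, where $t$ is a new latch of colour $f$.

Within $\pi^\circ$, every letter other than $f$ is followed by $fff$. So, for any word $U$, no occurrence of $cf^jd$ in $\pi^\circ U$ starts within $\pi^\circ$. Every word of $L(\pi)$ begins with $cf^jd$, and therefore
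$$\text{if } U \text{ avoids }\pi,\text{ then }\pi^\circ U\text{ avoids }\pi .\tag{3}$$

**The two patterns.** Let $\mathcal S_n$ be the system of Proposition 8 for these tests and locks, with $R=x_a$ and $e=a$. Let $M=4+\max|\pi^\circ|$, the maximum being over all tests. We set
$$\alpha_n=\langle\mathcal S_n\rangle_M\qquad\text{and}\qquad\beta=\alpha_n\setminus V .$$
The integer $n$ appears only as an exponent of $x_b$. Hence neither $\beta$ nor the set of variables of $\alpha_n$ depends on $n$.

Assume that $n\notin H$, and let $\sigma$ be any substitution. We show that some $\tau\sqsubseteq_{\mathcal S_n}\sigma$ erases $V$.

- Suppose that $\sigma(x_a)=\varepsilon$. Let $\tau$ erase $V$ and agree with $\sigma$ elsewhere. Each row $\hat\pi\delta$ is mapped to a prefix of its value under $\sigma$. The other rows keep their values, as they contain neither $x_b$ nor $y$.
- Suppose that $\sigma(x_a)\ne\varepsilon$. If $\sigma$ passed all tests, the first two components and Claim A would give a trajectory of $g$ from $n$ to $1$. So $\sigma$ fails a test, and Proposition 8(1) provides $\tau$.

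By Lemma 5(1), $L(\alpha_n)=L(\beta)$.

Assume now that $n\in H$. Let $k$ be least such that $g^k(n)=1$, and let $n_\ell=g^\ell(n)$. Then $k\ge1$, and $n_0,\dots,n_k$ are pairwise distinct. Choose $\sigma$ with $\sigma(x_a)=a$, $\sigma(x_b)=b$ and $\sigma(\Omega_n)=[n_0,\dots,n_k]$. It passes the tests of the first two components, and those of the third by Claim B.

By (3), Proposition 8(2) applies. After redefining $\sigma$ outside $V$, every $\tau\sqsubseteq_{\mathcal S_n}\sigma$ satisfies $\tau(x_a)=a$, and so does not erase $V$. The runs of $a$ in the words $\sigma(\delta)$ have length at most 3, so no row is mapped to a word with the factor $a^M$. By Lemma 5(2), $L(\alpha_n)\ne L(\beta)$. ∎

Call a pattern $\alpha$ a *morphic image* of a pattern $\alpha'$ if $\alpha=\varphi(\alpha')$ for some morphism $\varphi$ of $(\Sigma\cup X)^*$ that fixes every letter. This implies $L(\alpha)\subseteq L(\alpha')$. It is also decidable, since each variable of $\alpha'$ must be mapped to a factor of $\alpha$.

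**Corollary 10.** Let $|\Sigma|\ge2$.

1. There are two equivalent patterns, one of which is not a morphic image of the other. Hence the conjecture of Ohlebusch and Ukkonen fails over every finite alphabet with at least three letters.
2. No algorithm computes, from a pattern, an equivalent pattern of minimal length.

*Proof.* If the first item were false, equivalence would amount to being morphic images of each other, and would be decidable.

For the second item, take $\beta$ from Theorem 9. Up to renaming, there are finitely many patterns of minimal length generating $L(\beta)$. Given a minimisation algorithm, one could decide whether $L(\alpha_n)=L(\beta)$ by looking up its output on $\alpha_n$ in this fixed finite list. ∎

## 5 Undecidability with one spare letter

The patterns of Theorem 9 use every letter of $\Sigma$, whereas two spare letters are known to make the problem decidable. We now close the gap.

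**Theorem 11.** Let $T\subseteq\Sigma$. The problem $\mathrm{EQ}(\Sigma,T)$ is decidable if $|\Sigma|=1$ or $|\Sigma\setminus T|\ge2$. In all other cases it is $\Pi^0_1$-complete, even with one suitably chosen pattern fixed and a bounded number of variables in the other.

The decidable cases are not new, and Appendix B recalls their proof. In the remaining cases, we can choose distinct letters $a$ and $b$ with $\Sigma\setminus\{b\}\subseteq T$. It then suffices to remove $b$ from our construction. We replace it by a variable $h$ that can be held at the value $b$, and can be erased whenever it has any other value.

**Lemma 12.** There is a system $\mathcal B$, in which $b$ does not occur, with a variable $h$ such that:

1. for every $\sigma$ with $\sigma(h)\ne b$, some $\tau\sqsubseteq_{\mathcal B}\sigma$ erases $h$;
2. for some $\sigma$ with $\sigma(h)=b$, every $\tau\sqsubseteq_{\mathcal B}\sigma$ satisfies $\tau(h)=b$.

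*Proof.* Let $R=h\,h_1^2\,h_2^3$. For all $c,d,d'\in\Sigma\setminus\{b\}$, consider the following tests over $\{h,h_1,h_2\}$. Each has its own latch $t$, of colour $b$.

| Test $(\delta,\pi)$ | Lock $\hat\pi$ | Word $\pi^\circ$ |
|---|---|---|
| $(R^3,\ c\,u^2v^3\,d)$ | $c\,t\,u^2v^3\,d$ | $cbd$ |
| $(R^3,\ c\,u\,d\,u\,d')$ | $c\,t\,u\,d\,u\,d'$ | $cbdd'$ |

Let $\mathcal B$ be the system of Proposition 8 for these tests, this $R$, and $e=b$. The letter $b$ does not occur in it.

For the first item, the case $\sigma(h)=\varepsilon$ is trivial. Assume that $\sigma(h)\notin\{\varepsilon,b\}$.

- Suppose that $\sigma(R)\in b^*$. Then $|\sigma(R)|\ge2$. By Example 2, we can erase $h$ and choose new values for $h_1$ and $h_2$ without changing the value of $R$. These three variables occur in $\mathcal B$ only through $R$, so all rows keep their values.
- Otherwise, $\sigma(R^3)$ has a factor $c\,b^i\,d\,b^j\,d'$ with $c,d,d'\ne b$. If $i=j$, a test of the second kind fails. If $i\ne j$, one of them differs from 1, and a test of the first kind fails by Example 2. We conclude by Proposition 8(1).

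For the second item, let $\sigma(h)=b$ and $\sigma(h_1)=\sigma(h_2)=\varepsilon$, so that $\sigma(R^3)=bbb$. The word $cbd\,bbb$ has just two letters other than $b$, so a match of $c\,u^2v^3\,d$ would require $u^2v^3=b$. The word $cbdd'\,bbb$ has just three such letters, so a match of $c\,u\,d\,u\,d'$ would require both $u=b$ and $u=\varepsilon$. Neither is possible, hence Proposition 8(2) applies. For the resulting $\sigma$, every $\tau\sqsubseteq_{\mathcal B}\sigma$ satisfies $\tau(h\,h_1^2h_2^3)=b$, and therefore $\tau(h)=b$. ∎

*Proof of Theorem 11 (undecidable cases).* Take $\mathcal S_n$ and $V$ from the proof of Theorem 9, and take $\mathcal B$ on variables disjoint from those of $\mathcal S_n$. Let $\mathcal S'_n$ consist of the rows of $\mathcal B$ and of the rows of $\mathcal S_n$ with every $b$ replaced by $h$.

Assume that $n\notin H$, and let $\sigma$ be any substitution. We show that some $\tau\sqsubseteq_{\mathcal S'_n}\sigma$ erases $V$.

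If $\sigma(h)=b$, take the substitution $\tau\sqsubseteq_{\mathcal S_n}\sigma$ found in the proof of Theorem 9, and let it agree with $\sigma$ on the variables of $\mathcal B$. Both substitutions map $h$ to $b$, so $\tau\sqsubseteq_{\mathcal S'_n}\sigma$.

If $\sigma(h)\ne b$, define $\tau$ on the variables of $\mathcal B$ by Lemma 12(1), so that it erases $h$. Let $I$ be the set of tests $(\delta,\pi)$ of Section 4 in which $b$ occurs. This set is non-empty, and each such $\pi$ is one of the words $ba^jb$ or $cb$. Let $\tau$ erase $V$ and the latches of the tests in $I$, and agree with $\sigma$ on the variables of the other locks of $\mathcal S_n$. We check the rows coming from $\mathcal S_n$.

- The row of a test outside $I$ is mapped to a prefix of its value under $\sigma$.
- For $\pi=ba^jb$, the row is $h\,t^3a^j\,h\,t^3\,\delta$. It is mapped to $a^j$, a factor of its value under $\sigma$.
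- For $\pi=cb$, the row is $c\,t^3\,h\,t^3\,\delta$. It is mapped to $c$, a factor of its value under $\sigma$.
- The remaining rows are handled by Lemma 6(1), applied to $I$.

Assume now that $n\in H$. Combine the substitution built for this case in the proof of Theorem 9 with that of Lemma 12(2), and call the result $\sigma$. Let $\tau\sqsubseteq_{\mathcal S'_n}\sigma$. The rows of $\mathcal B$ give $\tau(h)=b=\sigma(h)$. Hence $\tau\sqsubseteq_{\mathcal S_n}\sigma$, and so $\tau(x_a)=a$. Moreover, $\sigma$ maps the rows of $\mathcal B$ to fixed words. There is thus a constant $M'\ge M$, independent of $n$, such that no row of $\mathcal S'_n$ is mapped to a word with the factor $a^{M'}$.

Let $\alpha'_n=\langle\mathcal S'_n\rangle_{M'}$ and $\beta'=\alpha'_n\setminus V$. Neither contains $b$, and neither $\beta'$ nor the set of variables depends on $n$. By Lemma 5, $L(\alpha'_n)=L(\beta')$ iff $n\notin H$. ∎

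## 6 Conclusion

**Table 1.** Summary: decidability of equivalence for erasing patterns over a finite alphabet.

| Alphabet | Spare letters | Equivalence |
|---|---|---|
| One letter | any number | decidable (folklore) |
| At least two letters | two or more | decidable [5, 9, 14] |
| At least two letters | one | $\Pi^0_1$-complete (Theorem 11) |
| At least two letters | none | $\Pi^0_1$-complete (Theorem 9) |

We proved that equivalence of erasing pattern languages is undecidable, and that this already holds for the question whether a pattern generates one fixed language. The proof pads an equality of languages so that defective substitutions no longer affect it, and implements this padding by erasure instead of union. Table 1 gives the resulting classification.

Two questions are left open. Our bound on the number of variables depends on a universal counter machine and on the alphabet, and the least number of variables for which undecidability holds remains to be found. In addition, Lemma 5 relies on variables that occur only once, so our proof does not cover patterns in which every variable is repeated.

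## References

1. É. André, S. Dépernet and E. Lefaucheux. Buffered control for opacity in timed automata. In *CONCUR*, LIPIcs 391, article 11, 2026. arXiv:2606.28170.
2. D. Angluin. Finding patterns common to a set of strings. *Journal of Computer and System Sciences*, 21(1):46–62, 1980.
3. J. Bremer and D. D. Freydenberger. Inclusion problems for patterns with a bounded number of variables. *Information and Computation*, 220–221:15–43, 2012.
4. J. H. Conway. Unpredictable iterations. In *Proceedings of the 1972 Number Theory Conference*, University of Colorado, pages 49–52, 1972.
5. G. Filè. The relation of two patterns with comparable languages. In *STACS*, LNCS 294, pages 184–192, 1988.
6. D. D. Freydenberger. Extended regular expressions: succinctness and decidability. *Theory of Computing Systems*, 53(2):159–193, 2013.
7. D. D. Freydenberger and D. Reidenbach. Bad news on decision problems for patterns. *Information and Computation*, 208(1):83–96, 2010.
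8. T. Jiang, E. Kinber, A. Salomaa, K. Salomaa and S. Yu. Pattern languages with and without erasing. *International Journal of Computer Mathematics*, 50:147–163, 1994.
9. T. Jiang, A. Salomaa, K. Salomaa and S. Yu. Decision problems for patterns. *Journal of Computer and System Sciences*, 50(1):53–63, 1995.
10. G. Kucherov and M. Rusinowitch. Undecidability of ground reducibility for word rewriting systems with variables. *Information Processing Letters*, 53(4):209–215, 1995.
11. M. L. Minsky. *Computation: Finite and Infinite Machines*. Prentice-Hall, 1967.
12. D. Nowotka and M. Wiedenhöft. The equivalence problem of E-pattern languages with regular constraints is undecidable. In *CIAA*, 2024.
13. D. Nowotka and M. Wiedenhöft. The equivalence problem of E-pattern languages with length constraints is undecidable. In *CPM*, 2025.
14. E. Ohlebusch and E. Ukkonen. On the equivalence problem for E-pattern languages. *Theoretical Computer Science*, 186:231–248, 1997.
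15. D. Reidenbach. An examination of Ohlebusch and Ukkonen's conjecture on the equivalence problem for E-pattern languages. *Journal of Automata, Languages and Combinatorics*, 12(3):407–426, 2007.
16. T. Shinohara. Polynomial time inference of extended regular pattern languages. In *RIMS Symposia on Software Science and Engineering*, LNCS 147, pages 115–127, 1983.

## A Proof of Lemma 3

There is a deterministic two-counter machine whose set of halting inputs is $\Sigma^0_1$-complete [11]. Each instruction either increments a counter, or tests a counter for zero and decrements it when it is positive. We may assume that the machine empties both counters before entering its unique halting state.

Assign distinct primes $P_s\ge5$ to the non-halting states $s$, and set $P_s=1$ for the halting state. Encode the configuration $(s,m_1,m_2)$ by $P_s2^{m_1}3^{m_2}$, and let $p=6\prod_sP_s$.

Consider a residue $0\le i<p$ that is divisible by exactly one of the primes $P_s$. It determines a state, and which counters are zero. On configurations with this residue, a step of the machine multiplies the code by a fixed positive rational $r_i$, whose denominator divides both $i$ and $p$. For all other residues, let $r_i=1$. The integers $\lambda_i=r_ip$ and $\mu_i=r_ii$ define a Conway function $g$, with $g(n)=r_in$ for $n\equiv i \pmod p$.

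The machine halts from an initial configuration iff the trajectory of its code under $g$ reaches 1. Since $H$ is recursively enumerable, it is $\Sigma^0_1$-complete. ∎

## B The decidable cases of Theorem 11

Suppose that $\Sigma=\{a\}$. If $\alpha$ has $k$ occurrences of $a$, and its variables occur $k_1,\dots,k_m$ times, then $L(\alpha)=a^k(a^{k_1})^*\cdots(a^{k_m})^*$. Equivalence of regular expressions is decidable.

Suppose now that $c$ and $d$ are distinct spare letters. We recall the argument of [9, 14] showing that $L(\alpha)\subseteq L(\beta)$ holds only if $\alpha$ is a morphic image of $\beta$. The converse always holds, so inclusion and equivalence are then decidable.

The case of an empty $\beta$ is trivial, so let $N=|\beta|\ge1$. Let $x_1,\dots,x_m$ be the variables of $\alpha$, and define
$$\sigma(x_i)=\prod_{j=1}^{N}c\,d^{\,iN+j}\,c .$$
Call the factors of these products *blocks*. They are pairwise distinct, and they occur in $\sigma(\alpha)$ only at their displayed, pairwise disjoint positions.

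Take $\tau$ with $\tau(\beta)=\sigma(\alpha)$. The images of the $N$ symbols of $\beta$ split this word at $N-1$ points, each of which cuts at most one occurrence of a block. So for every $i$, some block $B_i$ of $\sigma(x_i)$ has none of its occurrences cut.

For a factor $U$ of $\sigma(\alpha)$, define the pattern $\mathrm{dec}(U)$ by reading $U$ from left to right, keeping the letters of $T$, writing $x_i$ for each occurrence of $B_i$, and dropping everything else. Set $\varphi(z)=\mathrm{dec}(\tau(z))$ for each variable $z$ of $\beta$. The letters of $\alpha$ and $\beta$ belong to $T$, and no occurrence of any $B_i$ is cut. Hence $\varphi(\beta)=\mathrm{dec}(\sigma(\alpha))=\alpha$. ∎
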